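\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\uA}{\underline A}
\newcommand{\uD}{\underline D}
\newcommand{\uF}{\underline F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\td}{\widetilde}

\begin{document}

\title[Yang--Mills fields of bounded critical norm]{Regularity and Scattering for High Dimensional Yang--Mills Fields of Bounded Critical Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

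\begin{abstract}
We consider the Yang--Mills equations on $\R^{1+n}$, with $n\ge6$ even. We prove that a smooth solution whose gauge covariant critical norm $\dot H_A^{(n-4)/2}$ stays bounded is global and scatters. No smallness or symmetry is assumed. A counterexample is reduced to a single lump which does not radiate. We show that this lump has finite energy, is smooth, and moves along a timelike line, and we exclude it with a Carleman estimate. The linear theory rests on a short parametrix construction which allows connections of large critical norm.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns large solutions of the Yang--Mills equations above the energy critical dimension. Krieger and Sterbenz \cite{KS} showed that in even dimensions $n\ge6$ a smooth solution stays smooth for all time if its scale invariant Sobolev norm is small. We prove that it is enough for this norm to be \emph{bounded}, and that the solution then scatters. Growth of the critical norm is therefore the only way in which a Yang--Mills field in these dimensions can become singular or fail to disperse.

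Let $G$ be a compact Lie group, and let $D=\pa+[A,\cdot\,]$ be a $G$-connection over $\R^{1+n}$, with metric $(-,+,\dots,+)$. Its curvature is $F_{\alpha\beta}=\pa_\alpha A_\beta-\pa_\beta A_\alpha+[A_\alpha,A_\beta]$, and the equations are
\begin{equation}\label{YM}
D^\alpha F_{\alpha\beta}=0 .
\end{equation}
We write $\uA,\uD,\uF$ for the spatial parts and $E_j=F_{0j}$. Cauchy data are pairs $(\uA,E)$ with $D^jE_j=0$. As in \cite{KS}, we set $\|F\|_{\dot H^k_A}=\|\uD^kF\|_{L^2(\R^n)}$. A smooth solution is \emph{regular} if these norms are locally bounded in time for every $k\ge0$. By the classical local theory, regular solutions are unique up to gauge, have finite speed of propagation, and continue as long as all these norms stay bounded.

The tensor $Q_{\alpha\beta}=\la F_{\alpha\gamma},F_\beta{}^\gamma\ra-\frac14g_{\alpha\beta}\la F_{\gamma\delta},F^{\gamma\delta}\ra$ is divergence free, and
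\begin{equation}\label{trace}
Q_{00}=\tfrac12\big(|E|^2+|\uF|^2\big)=\tfrac12|F|^2,\qquad \sum_jQ_{jj}=\tfrac{n-2}2|E|^2-\tfrac{n-4}2|\uF|^2 .
\end{equation}
The scaling of \eqref{YM} preserves the norm $\dot H_A^{(n-4)/2}$. For $n=4$ this is the energy. In that dimension Krieger and Tataru \cite{KT} solved the small data problem, and Oh and Tataru \cite{OT1,OT3} proved that a solution either scatters or bubbles off a soliton. Their local theory \cite{OT2} covers all $n\ge4$.

For $n\ge5$ smooth solutions can blow up \cite{CST}, and there is a self-similar mechanism which is stable in the equivariant class \cite{Do,Gl}. Along a self-similar blowup the critical norm diverges, although only logarithmically. The question left by \cite{KS} is whether this norm governs all large solutions. For the Navier--Stokes equations the analogous statement is the theorem of \cite{ESS}. For supercritical wave equations such results were obtained in the defocusing case \cite{KM,KV,Bu}, in the radial focusing case \cite{DKM,DR}, and for equivariant wave maps \cite{DL}. These proofs use either a sign or a symmetry. We know of no earlier result of this kind for the supercritical Yang--Mills equations.

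\begin{thm}[Bounded critical norm implies regularity and scattering]\label{main}
Let $n\ge6$ be even and let $G$ be compact. For every $M$ there is $C(M)$ such that any regular solution on an interval $I$ with
\[
\sup_{t\in I}\|F(t)\|_{\dot H_A^{(n-4)/2}}\le M
\]
satisfies $\|F\|_{L^{(n+1)/2}(I\times\R^n)}\le C(M)$. If $I=[0,T_+)$ is the maximal forward interval of existence, then $T_+=\infty$, every norm $\|F(t)\|_{\dot H^k_A}$ is bounded, and $\|F(t)\|_{L^{n/2}}\to0$. Moreover, for large $t$ there are a Coulomb gauge and a solution of $\Box A^+=0$ such that
\[
\|\pa_{t,x}(\uA-A^+)(t)\|_{H^k}\to0\quad\text{as }t\to\infty,\ \text{for every }k\ge0 .
\]
\end{thm}

\begin{rem}
In particular the critical norm is unbounded at every singularity. It is also unbounded on $[0,T_+)$ whenever $\int\operatorname{tr}\uF^{\wedge n/2}\neq0$, because this number is conserved. Instantons show that the theorem is false for $n=4$. We take $n$ even, as in the main theorem of \cite{KS}, so that the critical norm is the integral of a local density. Odd dimensions are not treated here.
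\end{rem}

\begin{rem}
There are two main obstacles. A large connection has no good global gauge and is not a perturbation of the flat one, so the usual profile decomposition is unavailable. We replace it with a transport argument on light cones which needs only the critical norm. Also, the virial \eqref{trace}, which excludes lumps for $n=3$ \cite{Co}, has no sign for $n\ge5$. We show instead that a lump is stationary.

Several ideas are borrowed. The minimal counterexample scheme is that of Kenig and Merle, and the intermediate goals of subluminality and finite energy are those of \cite{KV}. Energy dispersion comes from \cite{ST,OT1}, and excision of data from \cite{OT2}. The parametrix and the notion of a decomposable symbol go back to Rodnianski and Tao \cite{RT} and to \cite{KS}. We build the symbol as an ordered product over frequencies, as in \cite{ST,KT}. The use of unique continuation from infinity to prove stationarity follows Alexakis and Schlue \cite{AS}. For the energy critical wave equation on $\R^3$, rigidity of nonradial compact solutions was recently obtained in \cite{CHS}.
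\end{rem}

\section{Notation}

We set $s=\frac{n-4}2$ and define $p,q$ by
\[
\frac np=\frac{n-3}2,\qquad \frac nq=\frac n2-\frac54 .
\]
The symbols $\nabla,\uD$ denote spatial derivatives, and $\pa,D$ space-time derivatives. In schematic formulas a dot is any bilinear map with constant coefficients. We write $\|\cdot\|_r$ for the norm of $L^r(\R^n)$, and $L^aL^r=L^a_tL^r_x$. For dyadic $\mu$, $P_\mu$ is the Littlewood--Paley projection to $\mu/2\le|\xi|\le2\mu$. Implicit constants may depend on $n,G,M$, and $o_\delta(1)$ tends to zero with $\delta$. We use fixed constants
\[
0<\ep_0\ll\ep_1\ll\kappa_0\ll1,
\]
chosen from right to left in terms of $M$.

For a dyadic sequence $c$, let $\|c\|$ be its $\ell^2$ norm, and let $\|c\|_{(\mu)}$ be the $\ell^2_\nu$ norm of $\min\{(\nu/\mu)^{1/100},(\mu/\nu)^{s+1/4}\}c_\nu$. We put
\[
\td c_\mu=\sum_\nu\min\{(\nu/\mu)^{\varsigma},(\mu/\nu)^{s+1/4+\varsigma}\}\,c_\nu ,
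\]
where $\varsigma\in(\frac1{100},\frac1{12})$ may decrease from line to line. The map $c\mapsto\td c$ is bounded in all these norms, uniformly in $\mu$.

\section{Gauge-theoretic preliminaries}

We embed $G$ in $SO(m)$, $m\ge3$, and work with the larger group. The \emph{mass} of a solution in $\Omega\subset\R^n$ is the scale invariant quantity
\[
\cM(t,\Omega)=\sum_{j=0}^s\int_\Omega|\uD^jF(t)|^{\frac n{j+2}}\,dx .
\]
By the Kato and Sobolev inequalities it is controlled by the critical norm. After renaming $M$, \emph{we assume that $\cM(t,\R^n)\le M$.}

The equation \eqref{YM} and the Bianchi identity say that $(d_A+d_A^*)F=0$. Clifford multiplication by $dt$ turns this into
\begin{equation}\label{dirac}
(D_t-\cD)F=0,\qquad \cD=\alpha^jD_j ,
\end{equation}
where the $\alpha^j$ are symmetric anticommuting involutions of $\Lambda^*\R^{1+n}$. Commuting derivatives gives
\begin{equation}\label{comm}
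\begin{gathered}
(D_t-\cD)\uD^kF=\sum_{i+j=k-1}\uD^iF\cdot\uD^jF,\\
\Box_AD^kF=\sum_{i+j=k}D^iF\cdot D^jF .
\end{gathered}
\end{equation}
By the first identity, scale invariant bounds for $\uD^jF$ pass to $D^jF$.

\begin{lem}[Coulomb gauge]\label{coulomb}
If a regular solution has $\sup_t\|F\|_{n/2}$ small, then it has a gauge in which $\operatorname{div}\uA=0$, $\pa A\in L^\infty_{loc}H^k$ for all $k$, and at each time
\[
\|A\|_n+\|\pa A\|_{n/2}\les\|F\|_{n/2},\qquad\|\pa A\|_{\dot H^s}\les\|F\|_{\dot H_A^s}.
\]
\end{lem}

This is Uhlenbeck's lemma \cite{U} in the form of \cite[\S\S3, 5]{KS}, with $A_0\in L^n$ determined by $\operatorname{div}(\uD A_0+E)=0$. The second bound needs no further smallness. Indeed, $\nabla A$ is a singular integral of $F+A\cdot A$, so the norms $\|\nabla^jA\|_{n/(j+1)}$ can be estimated in succession. The time derivatives are then read off from the equations.

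We also use the small data theorem \cite[Theorem 1.1]{KS}: regular data of small critical norm have a global regular solution, whose critical norm stays comparably small.

\begin{lem}[Excision]\label{excise}
Let $A$ be regular and let $0<100\rho\le\rho'\le\infty$. If $\cM(t_0,\{\rho<|x|<\rho'\})\le\delta\ll1$, then there is a global regular solution of total mass $o_\delta(1)$ which is gauge equivalent to $A$ on
\[
\{4\rho+|t-t_0|<|x|<\rho'/4-|t-t_0|\}.
\]
\end{lem}

\begin{proof}
By the small data theorem it suffices to modify the data near each end of the annulus, making them flat on the discarded side. Rescale that end to $\{1<|x|<8\}$ and let $\Omega=\{2<|x|<4\}$. Uhlenbeck's lemma gives Coulomb gauges on finitely many balls covering $\overline\Omega$. A transition function satisfies $\Delta g=\uA\cdot\nabla g$, and the right side is small in $B^s_{2,1}$. Thus $g$ is uniformly close to a constant. Since $\Omega$ is simply connected, the gauges can be patched into one with $\|\uA\|_{H^{s+1}(\Omega)}+\|E\|_{H^s(\Omega)}\le\eta^2$, where $\eta=o_\delta(1)$.

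Let $\chi$ equal one near the retained boundary sphere and zero near the other. Choose $X_i,Y_i$ so that the $[X_i,Y_i]$ form a basis of $\mathfrak{so}(m)$. Choose divergence free vector fields $b_i\in C_c^\infty(\Omega\setminus\operatorname{supp}\chi)$ with disjoint supports and unit $L^2$ norm. Set $\uA'=\chi\uA+\eta\sum X_ib_i$.

Let $\mathsf B$ be Bogovskii's right inverse of the divergence. For every $k$ it maps functions of mean zero in $H_0^k(\Omega)$ to $H^{k+1}_0(\Omega)$ \cite[\S III.3]{Ga}. Given $h$, write $\int h=\sum c_i[X_i,Y_i]$ and put
\[
h'=h-\sum c_i[X_i,Y_i]|b_i|^2,\qquad Sh=\mathsf Bh'+\eta^{-1}\sum c_iY_ib_i .
\]
Then $\operatorname{div}_{A'}Sh=h+\uA'\cdot\mathsf Bh'$. The last term has norm $O(\eta)$ as an operator on $H_0^{s-1}$, and it gains a derivative. So there is a smooth $h$ of size $O(\eta^2)$ in $H_0^{s-1}$, vanishing to infinite order at $\pa\Omega$, for which $E'=\chi E+Sh$ satisfies the constraint. The pair $(\uA',E')$ has size $O(\eta)$.
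\end{proof}

\section{Analytic preliminaries}

A \emph{frame} is a triple $(t,x,\lambda)$ with $\lambda>0$. We give the set of frames the hyperbolic metric, and we call a family \emph{separated} if its mutual distances are at least one. Let $\cR_R=\{|t|+|x|+\lambda\le R\}$. A frame is an \emph{event} for a solution if
\[
\lambda^{4-n}\int_{B(x,\lambda)}|F(t)|^2\ge\ep_0^2 .
\]

\begin{lem}\label{events}
(a) For any time $t_*$, a separated family of events with $|t-t_*|\le R\lambda$ has at most $C(R,M)$ members.

(b) If there is no event at time $t$ with $|x-x_0|\le\rho$ and $\lambda\le\rho$, then $\|F(t)\|_{L^{n/2}(B(x_0,\rho))}\les\ep_0^{1/3}$.
\end{lem}

\begin{proof}
(a) By the local energy inequality, $\int_{B(x,(R+1)\lambda)}|F(t_*)|^2\ge\ep_0^2\lambda^{n-4}$. Since $n/2>2$, half of this is carried by the subset where $c\le\lambda^2|F(t_*)|\le c^{-1}$, for some $c=c(R,M)$. These subsets have bounded overlap, and each carries a fixed amount of $\int|F(t_*)|^{n/2}$.

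(b) For $\lambda\le\rho$ we have $|F|\les\lambda f+\ep_0\lambda^{-2}$, where $f\in L^{n/3}$ is the maximal function of $|\uD F|$. Optimizing in $\lambda$ gives $|F|\les\ep_0^{1/3}f^{2/3}+\ep_0\rho^{-2}$.
\end{proof}

The trace inequality for $\dot W^{1,n/(j+3)}$ gives, on any sphere $S\subset\R^n$,
\begin{equation}\label{sphere}
\int_S|D^jF|^{\frac{n-1}{j+2}}\les1,\qquad0\le j\le s-1 .
\end{equation}

Finally we record a simple form of decomposability. Let $\sigma>\frac{n-1}2$ and let $\{e_j\}$ be an orthonormal basis of $H^\sigma(\mathbb S^{n-1})$. By Sobolev embedding, $\sum|e_j(\omega)|^2\les1$. Write $\omega=\xi/|\xi|$. If $Tf=\int k(t,x,\xi)f(\xi)\,d\xi$ and $c(t,x,\omega)$ is matrix valued, then
\begin{equation}\label{decomp}
\Big|\int c\,k\,f\,d\xi\Big|\le\|c(t,x,\cdot)\|_{H^\sigma}\Big(\sum_j|T(e_jf)(t,x)|^2\Big)^{1/2}.
\end{equation}
By Minkowski's inequality, the square function obeys every bound $L^2\to L^aL^r$ with $a,r\ge2$ that $T$ does.

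\section{Reduction to counting events; the main a priori estimate}

\begin{thm}[Main a priori estimate]\label{count}
A separated family of events of a regular solution of mass at most $M$ has at most $N(M)$ members.
\end{thm}

This is proved in Sections \ref{Smin}--\ref{Srig}. We use two propositions, whose proofs in Sections \ref{Sdisp} and \ref{Spar} are independent of those sections.

Let $M_1$ be the bound for $\|\pa A\|_{\dot H^s}$ which Lemma \ref{coulomb} gives at mass $M+1$. A \emph{dispersed solution} on $I\times\R^n$ is a regular solution with
\[
\operatorname{div}\uA=0,\qquad\|\pa A\|_{\dot H^s}\le M_1,\qquad\|A\|_n+\|\pa A\|_{n/2}\le\ep\le\ep_1
\]
at all times, or a weak limit of such solutions. For $\kappa\le\frac1{16}$ we set
\begin{gather*}
a_\mu(t)=\mu^s\|P_\mu\pa A\|_2,\qquad b_\mu(t)=\mu^{s-3/4}\|P_\mu\pa A\|_q,\qquad V=(\pa A_0,\,A\cdot A),\\
g_\mu=\Box P_\mu\uA+2[P_{\le\kappa\mu}A^\alpha,\pa_\alpha P_\mu\uA].
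\end{gather*}

\begin{prop}[Dispersed solutions]\label{disp}
A dispersed solution has the following properties, for any $t_0\in I$.

(a) $\sup_t\|a(t)\|^2+\int_I\|b(t)\|^2dt\les\|a(t_0)\|^2$, and likewise for each norm $\|\cdot\|_{(\mu)}$.

(b) If $u\in L^\infty H^1$ solves $(D_t-\cD)u=g$, and $1\le j\le s$, then
\[
\|\uD^ju\|_{L^\infty L^2}+\|\uD^{j-1}u\|_{L^2L^p}\les\|\uD^ju(t_0)\|_2+\|\uD^jg\|_{L^1L^2}.
\]

(c) If the solution is regular, every norm $\|F(t)\|_{\dot H^k_A}$ is bounded on $I$.

(d) At each time,
\begin{gather}
\mu^{s-1}\|\Box P_\mu\uA\|_2+\mu^s\|P_\mu V\|_2\les\ep\,\td a_\mu,\label{d1}\\
\mu^{n/q-2}\|\Box P_\mu\uA\|_q+\|P_\mu A_0\|_\infty\les\td{(b^2)}_\mu,\qquad
\mu^s\|g_\mu\|_2\les_\kappa\|b\|\,\td b_\mu.\label{d2}
\end{gather}
\end{prop}

Next, let $B=\sum B_\nu$ be a spatial one-form on a compact time interval $I$, with values in real skew matrices. Assume that $B_\nu$ is divergence free, has frequency $\sim\nu$, and satisfies $\nu^s\|\pa B_\nu\|_{L^\infty L^2}\les M_1$. Put
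\[
Z(B)=\sum_\nu\Big(\nu^{2s-3/2}\|\pa B_\nu\|_{L^2L^q}^2+\nu^{n/q-2}\|\Box B_\nu\|_{L^1L^q}\Big).
\]
We allow $(B,\pa_tB)$ to jump at finitely many times. In that case the $L^q$ norms of the jumps of $\pa B_\nu$ are added to $\|\Box B_\nu\|_{L^1L^q}$.

\begin{prop}[Half-wave parametrix]\label{param}
Suppose that $B_\nu=0$ for $\nu>\kappa_0$ and that $Z(B)\le1$. For $0<\nu_0<\kappa_0$ there is an orthogonal matrix $O(t,x,\omega)$ such that
\[
\Phi f(t,x)=\int e^{i(x\cdot\xi-t|\xi|)}O(t,x,\omega)f(\xi)\,d\xi
\]
has the following properties, for $f$ supported in $\frac1{16}\le|\xi|\le16$.

(i) $\|(\Phi f,\pa\Phi f)\|_{L^\infty L^2\cap L^2L^q}\les\|f\|_2$.

(ii) $\|(\Box+2B\cdot\nabla)\Phi f\|_{L^1L^2}\les(Z(B)+\nu_0|I|)\|f\|_2$.

(iii) Let $u_0,u_1$ be real, with frequencies in $[\frac14,4]$. Let $\chi$ equal one there and be supported in $\frac18\le|\xi|\le8$. If $f=(2\pi)^{-n}\chi\,\Phi(t_0)^*(u_0+i|\nabla|^{-1}u_1)$, then $\operatorname{Re}\Phi f$ has data $(u_0,u_1)$ at $t_0$, up to a relative error $o_{\kappa_0}(1)$ in $L^2\times L^2$.

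(iv) This $f$ splits as $f_++f_-$ with $\|f_\pm\|_2\les\|f\|_2$, so that for all $K\ge1$
\[
\|(\Phi f_\pm,\pa_t\Phi f_\pm)(t)\|_{L^2(|x|\le\pm t-K)}\les K^{-1}\|f\|_2 .
\]

(v) Fix $t_0$ and Schwartz data in (iii), and let $I=[t_0,T]$ and $\nu_0=T^{-2}$. For large $T$, the function $\psi=\Phi f$ satisfies at time $T$
\begin{gather*}
T^{\frac{n-1}2}\|\psi\|_\infty+\|(|x|-T)\psi\|_2\les(\log T)^C,\\
\|(\pa_t+\pa_r)\psi\|_2+\|\tfrac x{|x|}\wedge\nabla\psi\|_2\les T^{-4/5}.
\end{gather*}
\end{prop}

The operator $\Box+2B\cdot\nabla$ is symmetric. Hence, for $\psi=\operatorname{Re}\Phi f$, the pairing $\cW(u,\psi)=\int\la\pa_tu,\psi\ra-\la u,\pa_t\psi\ra\,dx$ satisfies
\begin{equation}\label{wronsk}
\operatorname{osc}_I\cW(u,\psi)\les\big(\|(\Box+2B\cdot\nabla)u\|_{L^1L^2}+(Z(B)+\nu_0|I|)\|u\|_{L^\infty L^2}\big)\|f\|_2 .
\end{equation}
Any jumps of $(u,\pa_tu)$ are counted in the first term.

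\begin{lem}[Localization]\label{local}
There is $L_0(M)$ with the following property. Let $|J|\le R$, and suppose there is no event with $t\in J$ and $|x-x_0|+\lambda\le L_0R$. Then on $J\times B(x_0,R)$ the solution is gauge equivalent to a regular dispersed solution on $J\times\R^n$.
\end{lem}

\begin{proof}
Fix a time in $J$ and a small $\delta$. One of the annuli $\{\rho<|x-x_0|<100\rho\}$, with $\rho=100^iR$ and $0\le i\le M/\delta$, has mass at most $\delta$. Lemma \ref{excise} gives a small solution which agrees with $A$ on $J\times\{5\rho<|x-x_0|<20\rho\}$. Use $A$ inside this region and the small solution outside. By Lemma \ref{events}(b), the result has mass at most $M+1$ and $\|F\|_{n/2}\les\ep_0^{1/3}+o_\delta(1)$. Now apply Lemma \ref{coulomb}.
\end{proof}

\begin{proof}[Proof that Theorem \ref{count} implies Theorem \ref{main}]
Take a maximal separated family of events $(t_i,x_i,\lambda_i)$. Every event has $|t-t_i|<C\lambda_i$ and $\lambda>\lambda_i/C$ for some $i$. Cut each interval $[t_i-C\lambda_i,t_i+C\lambda_i]$ into pieces of length $\lambda_i/(CL_0)$. This divides $I$ into $O(1)$ intervals $J$, none of which contains an event with $\lambda\le L_0|J|$. We may assume that $J$ is bounded.

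For a ball $B$ of radius $|J|/2$, apply Lemma \ref{local}, and then Proposition \ref{disp}(b) to a cutoff of $F$. This bounds $F$ in $L^2L^{2n/3}\cap L^\infty L^{n/2}$. By interpolation,
\[
\int_{J\times B}|F|^{\frac{n+1}2}\les|J|^{-1}\int_J\cM(t,2B)\,dt .
\]
Summing over $B$ and $J$ proves the space-time bound.

Let $I=[0,T_+)$. The scales of the events are bounded below and their times are bounded above. If $T_+<\infty$, then Lemma \ref{local} and Proposition \ref{disp}(c) bound all derivatives of $F$ on bounded sets up to time $T_+$. Lemma \ref{excise} with $\rho'=\infty$ does the same outside a large ball. The solution therefore continues, so $T_+=\infty$.

For large $t$ there are no events, so the solution is dispersed, and all its Sobolev norms are bounded. With the space-time bound, this gives $\|F(t)\|_{n/2}\to0$. In the Coulomb gauge, $\Box\uA$ and $\Delta A_0$ are singular integrals of $A\cdot(\pa A,A\cdot A)$, and the second factor is in $L^2L^{2n/3}$ by (a). Since $A\in L^\infty L^{2n/(n-2)}$, we get $A_0\in L^2L^p$. The flat Strichartz estimate and Gronwall's inequality then give $\uA\in L^2L^p$ and $\Box\uA\in L^1L^2$. This is scattering for $k=0$. The other cases follow by interpolation.
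\end{proof}

\section{Extraction of a minimal sequence}\label{Smin}

From now on we assume that Theorem \ref{count} fails. We may take all time intervals to be compact. Let $w=\uD^{s-1}\uF$, so that $\|Dw\|_2\les1$.

\subsection{Silent sequences}
Let $t_*$ be an endpoint of the time interval, and let $e=(t,x,\lambda)$ be a frame with $|t-t_*|\ge2\lambda$. Define
\[
\Sigma_e=\big\{y:\big||y-x|-|t-t_*|\big|\le\lambda\big\},\qquad\beta(e)=|\Sigma_e|^{-1/2}\int_{\Sigma_e}|Dw(t_*)| .
\]
Consider a sequence of regular solutions $A_k$ of mass at most $M$, whose time intervals exhaust $\R$. We call it \emph{silent} if $\sup_{\cR_R}\beta_k\to0$ for every $R$ and both endpoints.

\begin{lem}\label{exist}
There is a silent sequence for which $(0,0,1)$ is an event.
\end{lem}

\begin{proof}
Suppose $|\Sigma_e\cap\Sigma_{e'}|\ge\delta|\Sigma_e|^{1/2}|\Sigma_{e'}|^{1/2}$. We claim that $e$ and $e'$ are at distance $O_\delta(1)$. Let $\rho,\rho'$ be the radii. The shells have comparable volumes, and their intersection has volume $O(\lambda'\rho^{n-1})$ and $O(\lambda\rho'^{n-1})$. So $\lambda\sim\lambda'$ and $\rho\sim\rho'$. The intersection lies in a slab of width $O(\rho\lambda/|x-x'|)$. So $|x-x'|\les\lambda$, and then $|\rho-\rho'|\les\lambda$. This proves the claim.

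By Bessel's inequality, the frames with $\beta\ge1/j$ are therefore covered by $C_j$ hyperbolic balls of radius $C_j$. Call an event bad if, after rescaling it to $(0,0,1)$, either $\cR_j$ contains such a frame or an endpoint has $|t_*|\le3j$. A bad event has $|t-t'|\le C'_j\lambda$ for one of boundedly many times $t'$. By Lemma \ref{events}(a), a separated family contains boundedly many bad events. Since Theorem \ref{count} fails, for each $j$ some solution has an event which is not bad.
\end{proof}

\begin{lem}[Transport along light cones]\label{cone}
Let $A_k$ be silent and let $1\le U\le T/2$. Let $\varphi_k$ be sections at time $T$, supported in $||x|-T|\le U$, with $T^{(n-1)/2}\|\varphi_k\|_\infty+\|x\wedge\uD\varphi_k\|_2\le1$. Then
\[
\limsup_{k\to\infty}\Big|\int\la(D_t-D_r)w_k(T),\varphi_k\ra\,dx\Big|\les UT^{-1/4}.
\]
\end{lem}

\begin{proof}
Let $W=r^{(n-1)/2}w$ and $D_\pm=D_t\pm D_r$. Let $D_\omega$ and $\Delta_\omega$ be the covariant gradient and Laplacian in the angular variable. Unmarked norms are those of $L^2(\mathbb S^{n-1})$. By \eqref{comm},
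\[
D_+D_-W=r^{-2}\Big(\Delta_\omega-\tfrac{(n-1)(n-3)}4\Big)W+H,\qquad H=r^{\frac{n-1}2}\sum_{i+j=s-1}D^iF\cdot D^jF .
\]
By \eqref{sphere} and H\"older's inequality, $\|F\|\les r^{-2}$, $\|W\|\les r^{1/2}$ and $\|H\|_{L^1_\omega}\les r^{-3/2}$.

On each cone $t-r=u$ with $|u|\le U$, solve the heat equation
\[
D_+\sigma=r^{-3/2}\Delta_\omega\sigma,\qquad\sigma|_{t=T}=r^{\frac{n-1}2}\varphi_k .
\]
Let $N(u)$ be the initial value of $\|\sigma\|_{L^\infty}+\|D_\omega\sigma\|$, so that $\int N^2du\les U$. The maximum principle gives $|\sigma|\le N$. Since $[D_+,D_\omega]=O(r|F|)$,
\[
\tfrac12\tfrac d{dr}\|D_\omega\sigma\|^2+r^{-3/2}\|\Delta_\omega\sigma\|^2\les r^{-1}N\|D_\omega\sigma\| .
\]
Hence $\int_{r\le R}r^{-3/2}\|\Delta_\omega\sigma\|^2dr\les N^2\log^2(4R/T)$. Integrating by parts on the sphere,
\[
\Big|\frac d{dr}\int\la D_-W,\sigma\ra\,d\omega\Big|\les r^{-3/2}\big(\|\Delta_\omega\sigma\|+N\big)\big(1+\|D_-W\|\big).
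\]
Also $\iint_{r\sim R}\|D_-W\|^2dr\,du\les R$, by Hardy's inequality. So the integral of the right side over $r\sim R$ and $|u|\le U$ is $O(UR^{-1/4}\log(4R/T))$. Sum this over dyadic $R$ up to the final time $t_*$. At that time
\[
\Big|\iint\la D_-W,\sigma\ra\,d\omega\,du\Big|\les U\big(\sup_{\cR_{2U}}\beta_k+t_*^{-1/2}\big)\to0 .\qedhere
\]
\end{proof}

\begin{lem}\label{vanish}
Let $A_k$ be silent. Suppose that for each $R$ and all large $k$ there is no event in $\cR_R$ with $t\ge1$. Then $F_k\to0$ in $L^2_{loc}(\R^n)$, locally uniformly in time.
\end{lem}

\begin{proof}
By Lemma \ref{local}, after passing to a subsequence and changing gauge, $A_k$ converges weakly to a dispersed solution $A$ on $[1,\infty)$. The curvatures converge strongly in $L^2_{loc}$. By the energy inequality it suffices to show that $A=0$.

Suppose not. If $P_\mu\pa\uA(t)\to0$ in $L^2$ for every $\mu$, then $\|a(t)\|_{(1)}\to0$ by \eqref{d1}, and $A=0$ by Proposition \ref{disp}(a). So after rescaling, $u=P_1\uA$ has $\|\pa u(t_0)\|_2\ge c>0$ for arbitrarily large $t_0$. Take $B=\operatorname{ad}P_{\le\kappa_0}\uA$. By \eqref{d2}, both $Z(B)$ and $\|(\Box+2B\cdot\nabla)u\|_{L^1L^2}$ tend to zero on $[t_0,\infty)$ as $t_0\to\infty$. Fix a large such $t_0$, and take Schwartz data close to $(\pa_tu,\Delta u)(t_0)$ in Proposition \ref{param}(iii). By \eqref{wronsk}, $\cW(u,\psi)(T)\ge c'>0$ for all large $T$. By (v) and an integration by parts,
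\[
\cW(u,\psi)(T)=\int\la(\pa_t-\pa_r)u,\psi\ra\,dx+o(1).
\]

Since $\uA$ is divergence free, $u=\mathsf m\nabla^{s-1}d\uA$ for a multiplier $\mathsf m$ with Schwartz kernel. The difference
\begin{equation}\label{Pi}
\Pi=\pa\nabla^{s-1}d\uA-Dw
\end{equation}
is a sum of products of at least two factors, and $\nabla\Pi$ is bounded in $L^{2n/(n+2)}$. Its contribution is $o(1)$, because $\|\psi(T)\|_{2n/(n-2)}\les T^{-(n-1)/n}(\log T)^C$. The function $\mathsf m^*\psi$ also obeys (v). Let $\varphi$ be its radial cutoff to $||x|-T|\le U=T^{1/40}$. Then
\[
\int\la(D_t-D_r)w(T),\varphi\ra\,dx\ge c'/2 .
\]
The $A_k$ are bounded in $L^n$, so (v) shows that $T^{-1/5}\varphi$ is, up to a constant, admissible in Lemma \ref{cone}. Letting $k\to\infty$ gives $c'\les T^{\frac15+\frac1{40}-\frac14}$. This is false for large $T$.
\end{proof}

\subsection{Minimal sequences}
The \emph{size} of a sequence is
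\[
\sup_R\ \limsup_{k\to\infty}\ \sup_{|t|\le R}\cM_k(t,B_R).
\]
We often use the following diagonal construction. For each $j$ choose a silent sequence, a number $R_j$, an index $k_j$ and a frame in $\cR_{R_j}$, and rescale that frame to $(0,0,1)$. If each $k_j$ is large enough, the \emph{derived} sequence is silent, and its size is at most the upper limit of the sizes used.

Among silent sequences for which $(0,0,1)$ is an event, there is therefore one of least size $m_0$. We call any such sequence \emph{minimal}. A sequence derived from minimal ones by rescaling at events is again minimal.

\begin{lem}\label{minimal}
There are a constant $L$ and a function $R(\delta)$ with the following property. For any minimal sequence, any $R_1,\delta>0$, and all large $k$, every event $(t,x,\lambda)\in\cR_{R_1}$ satisfies:

(a) $\cM_k\big(t,B_{R_1}\setminus B(x,R(\delta)\lambda)\big)\le\delta$.

(b) $\lambda$ has a positive lower bound which is independent of $k$.

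(c) There are events $(t_\pm,x_\pm,\lambda_\pm)$ with $\lambda\le\pm(t_\pm-t)\le L\lambda$, $|x_\pm-x|\le L\lambda$ and $L^{-1}\le\lambda_\pm/\lambda\le L$.
\end{lem}

\begin{proof}
(a) Suppose that for some $\delta$ this fails with $R(\delta)=j$, for every $j$. Put $R_2=100jR_1$. Choose the offending $k$ so large that the mass in $B_{R_2}$ is at most $m_0+1/j$ at all times in $[-R_2,R_2]$. The derived sequence has size at least $m_0$. So for each $\delta'$ there is $R$ such that, for infinitely many $j$, the ball $B(x,R\lambda)$ has mass at least $m_0-\delta'$ at some time $t'$ with $|t'-t|\le R\lambda$. At that time the rest of $B_{R_2}$ has mass at most $2\delta'$. By Lemma \ref{excise}, $\cM_k(t,B_{R_1}\setminus B(x,5R\lambda))=o_{\delta'}(1)$. This is a contradiction for small $\delta'$ and $j>5R$.

(b) If $\lambda\to0$ along a subsequence, then (a) and H\"older's inequality give $F_k(t)\to0$ in $L^2_{loc}$ at the times of these events. By the energy inequality, $(0,0,1)$ is then not an event.

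(c) Otherwise, by (b) and up to time reversal, there is a derived minimal sequence with no events in $\cR_R\cap\{t\ge1\}$, for each $R$ and large $k$. This contradicts Lemma \ref{vanish}.
\end{proof}

By (b) and Lemma \ref{local}, a subsequence of a minimal sequence converges weakly in local Coulomb gauges. The \emph{limit connection} is locally gauge equivalent to a dispersed solution and has mass at most $M$. The curvatures converge in $L^2_{loc}$, locally uniformly in time. So the limit is not flat, and its tensor $Q$ is divergence free.

\section{The limit is subluminal and has finite energy}

A \emph{chain} is a sequence of events $e_i=(t_i,x_i,\lambda_i)$ with increasing times, in which each consecutive pair is related as in Lemma \ref{minimal}(c), in one order or the other.

\begin{lem}[Subluminality]\label{sublum}
There is $N$ such that for any minimal sequence, any $R_1$ and all large $k$, every chain $e_0,\dots,e_N$ in $\cR_{R_1}$ satisfies
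\[
|x_N-x_0|\le t_N-t_0-\max_i\lambda_i\le\big(1-\tfrac1{NL}\big)(t_N-t_0).
\]
\end{lem}

\begin{proof}
The second inequality is immediate. Any two events in $\cR_{R_1}$ satisfy $|x-x'|\le|t-t'|+C(\lambda+\lambda')$. Otherwise Lemmas \ref{minimal}(a) and \ref{excise} would leave too little mass in $B(x',\lambda')$.

Suppose the first inequality fails for every $N$. Let $\theta$ be the direction of $x_N-x_0$, and put $u=t-\theta\cdot x$. Along the chain $u$ is increasing up to an error $O(\max\lambda_i)$, and its total increment is less than $\max\lambda_i$. So its oscillation is $O(\max\lambda_i)$. Rescale at the largest event and pass to a subsequence, reversing time if necessary. We obtain a minimal sequence with a limiting infinite forward chain on which $\lambda_i\le1$ and $|u|\le C$. By Lemma \ref{minimal}(b), $t_i\to\infty$.

Apply Lemmas \ref{minimal}(a) and \ref{excise} at $e_i$, together with Proposition \ref{disp}(a). They show that the limit curvature has norm $o_\delta(1)$ in $L^{(n+1)/2}$ on $\{t\le t_i,\ u>C+4R(\delta)\lambda_i\}$. If $\liminf\lambda_i=0$, then $F=0$ on a half-space $\{u>C'\}$. Otherwise $F$ has finite norm on such a half-space, and we pass to a sequence derived at the $e_i$ with $i\to\infty$. In both cases we obtain a nonflat limit connection whose curvature vanishes for $u>C'$.

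The cone $\Gamma=\{|x|\le t+R\}$ meets the support of $F$ inside the slab $-R\le u\le C'$. Poincar\'e's inequality, used $s$ times, bounds the energy in this slab uniformly in time. So the total energy flux through $\pa\Gamma$ is finite. Let $e_\theta=Q_{00}+\theta^jQ_{0j}\ge0$. Integrating $\pa^\alpha(uQ_{0\alpha})=-e_\theta$ gives $\int_\Gamma e_\theta<\infty$. But $\pa_t+\theta\cdot\nabla$ is a causal Killing field, so the integral of $e_\theta$ over the sections of $\Gamma$ is nondecreasing. As $R$ is arbitrary, $e_\theta\equiv0$.

This means that $F=\sum_a\phi_a\,du\wedge dx^a$, where the $x^a$ are coordinates on $\theta^\perp$. The field equations give $D^a\phi_a=0$ and $D_a\phi_b=D_b\phi_a$, and the $D_a$ commute. Thus $|\phi|^2$ is subharmonic in the variables $x^a$. Since $F\in L^\infty L^{n/2}$, it vanishes. This is a contradiction.
\end{proof}

\begin{prop}\label{soliton}
There are a limit connection and a curve $y(t)$, with $|\dot y|\le1-c$ for some $c>0$, which have the following properties.

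(S1) The energy is finite and positive. The energy and the mass in $\{|x-y(t)|>R\}$ tend to zero as $R\to\infty$, uniformly in $t$.

(S2) For some $v$ with $|v|<1$, $y(t)-y(t')=v(t-t')+o(|t-t'|)$ uniformly as $|t-t'|\to\infty$.

(S3) Space-time is covered, with bounded overlap, by cubes $\cB$ of side $r_\cB\sim1+|x-y(t)|$. On each $100\cB$ the connection is gauge equivalent to a dispersed solution.

(S4) $\sup_{t,x}\lambda^{4-n}\int_{B(x,\lambda)}|F(t)|^2\to0$ as $\lambda\to0$.
\end{prop}

\begin{proof}
\emph{Step 1. The curve.} Fix $j$ and start from $(0,0,1)$. As long as possible, pass from an event of scale $\lambda$ to one within space-time distance $j\lambda$ whose scale is in $[2\lambda,j\lambda]$. By Lemma \ref{events}(a) this stops after $O_j(1)$ steps. The sequence derived at the final events has, for each $R$ and large $k$, no event of scale at least $2$ in $\cR_R$. We work with this sequence.

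Take a limiting two-sided chain through $(0,0,1)$. Its times tend to $\pm\infty$, with bounded gaps. Let $y$ interpolate linearly between every $N$th event. By Lemma \ref{sublum}, $|\dot y|\le1-c$.

Let $R_k\to\infty$ slowly. As in Lemma \ref{local}, replace $A_k$ outside $B_{20R_k}$, for $|t|\le R_k$, by a solution of mass $o(1)$. Lemmas \ref{minimal}(a) and \ref{excise} show that the modified sequence satisfies
\begin{equation}\label{tight}
\lim_{R\to\infty}\ \sup_t\ \limsup_{k\to\infty}\cM_k\big(t,\{|x-y(t)|>R\}\big)=0 .
\end{equation}
Let $\ep$ be small. By \eqref{tight} and Lemma \ref{excise} there is $R_\ep$ with the following property. For each integer $j$ and large $k$, there is a global dispersed solution $A^{k,j}$ with $\sup_t\|a\|+\|b\|_{L^2\ell^2}\les\ep$, which is gauge equivalent to $A_k$ on $\{|x-y(j)|>R_\ep+|t-j|\}$. Set
\[
c_\mu=\sup_j\limsup_{k\to\infty}a_\mu^{k,j}(j).
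\]
Our main task is to prove
\begin{equation}\label{lowfreq}
c_\mu\les\mu^{s+1/5}.
\end{equation}

\emph{Step 2. Comparing consecutive solutions.} At time $j\pm1$, the solutions $A=A^{k,j}$ and $A'=A^{k,j\pm1}$ are related by a gauge transformation $g$ outside a ball of radius $O(R_\ep)$. We claim that after a constant gauge rotation
\begin{equation}\label{jump}
\|\pa\uA-\pa\uA'\|_{\frac{2n}{n+3}}\le C_\ep,\quad\text{and hence}\quad\nu^s\|P_\nu(\pa\uA-\pa\uA')\|_2\les C_\ep\nu^{s+3/2}.
\end{equation}
Let $h$ be $g$ cut off away from the ball. The two Coulomb conditions give $\Delta h=\nabla h\cdot\uA-\uA'\cdot\nabla h+f$, where $f$ is bounded in $L^{n/2}$ and has bounded support. The potentials are small in $L^n$. So this equation for $\nabla h$ is a contraction both in $L^n$ and in $L^{2n/(n+1)}$. After normalizing the limit of $h$ at infinity, we obtain bounds for
\[
h-1\in L^{\frac{2n}{n-1}},\qquad\nabla h\in L^{\frac{2n}{n+1}},\qquad\nabla^2h\in L^{\frac{2n}{n+3}}.
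\]
These bound $\nabla(\uA-\uA')$ and $E-E'$ in $L^{2n/(n+3)}$. The equation $\operatorname{div}(E+\uD A_0)=0$ then bounds $\nabla(A_0-A_0')$ in the same way. Since $\pa_t\uA=E+\uD A_0$, \eqref{jump} follows.

\emph{Step 3. Low frequencies escape.} Fix a large $K$ and a small $\mu$. We estimate $a_\mu^{k,j}(j)$, and by translation we take $j=0$ and $y(0)=0$. Let $J=\lceil K/\mu\rceil$. Define $A=A^{k,j}$ on $[j,j+1)$ for $0\le j<J$, and $A=A^{k,J}$ on $[J,\infty)$. Do the same for negative times. Choose the constant rotations so that \eqref{jump} holds at each jump. Let
\[
u=P_\mu\uA,\qquad B=\operatorname{ad}P_{\le\kappa_0\mu}\uA,\qquad\bar c=\|c\|_{(\mu)},\qquad\sigma=C_\ep K\mu^{s+1/2}.
\]
Now rescale $\mu$ to $1$. We omit terms which vanish as $k\to\infty$. By Proposition \ref{disp}(a), $\|a(t)\|_{(1)}\les\bar c$ for all $t$. Use \eqref{d1} and \eqref{jump} on the middle interval, which has length about $2K$, and use \eqref{d2} on the two half-lines. This gives
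\[
Z(B)\les K\ep^2+\sigma,\qquad\|(\Box+2B\cdot\nabla)u\|_{L^1L^2}\les K\ep\bar c+\sigma .
\]

For $t\ge2K$, the solution $A$ agrees with $A_k$ on $\{|x|>t-\frac34cK\}$, because $|\dot y|\le1-c$. As $t\to\infty$ this region recedes from the curve. So by \eqref{tight}, $\nabla^sF$ tends to zero there in $L^2$.

Let $\Lambda$ be convolution with $\Delta^n\phi$, where $\phi\in C_c^\infty(B_1)$ and $\hat\phi\ne0$ on $B_4$. Then $\|\Lambda F\|_2\les\bar c$, and $\Lambda F\to0$ in $L^2(|x|>t-\frac34cK+1)$. By \eqref{d1}, $\pa u$ is the convolution of $\Lambda F$ with a Schwartz kernel, up to an error $O(\ep\bar c)$ in $L^2$. Therefore
\[
\limsup_{t\to\pm\infty}\ \limsup_{k\to\infty}\|(u,\pa_tu)(t)\|_{L^2(|x|>|t|-cK/2)}\les(K^{-1}+\ep)\bar c .
\]

Take the data $(\pa_tu,\Delta u)(0)$ in Proposition \ref{param}(iii), with $\nu_0$ very small. Then $\cW(u,\operatorname{Re}\Phi f)(0)\gtrsim\|\pa u(0)\|_2\|f\|_2$. Split $f=f_++f_-$. By \eqref{wronsk} we may evaluate the pairing with $\Phi f_\pm$ at a large time $\pm t$. There $u$ is small outside the ball $|x|\le|t|-cK/2$, and by (iv) $\Phi f_\pm$ is small inside it. Using \eqref{d1} for $A_0$, we conclude that
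\[
c_\mu\les(K^{-1}+K\ep)\|c\|_{(\mu)}+C_\ep K\mu^{s+1/2}.
\]
This holds for small $\mu$, and $c$ is bounded. Choose $K$ large and then $\ep$ small. Taking the supremum of $c_\mu/(\mu^{s+1/5}+\eta)$ and letting $\eta\to0$ proves \eqref{lowfreq}.

\emph{Step 4. Conclusion.} Split the curvature of $A^{k,j}(j)$ at a frequency $\mu\le1$. By \eqref{lowfreq} and \eqref{d1}, the weak limit of the low part is $O(\mu^{1/5})$ in $L^2$. By \eqref{tight}, the high part is small in $L^2(|x-y(j)|>R)$ for large $R$, uniformly in $j$. This proves (S1).

Let $v$ be the ratio of momentum to energy. Differentiate the first moment of $Q_{00}$ about $y(t')$, cut off at radius $2|t-t'|$, and use (S1). This gives (S2), with $|v|\le1-c$.

By (S1), a ball of fixed radius about $y(t)$ always holds half the energy. By Lemma \ref{minimal}(a), the scales of the events therefore have a lower bound which is independent of $R_1$. Lemma \ref{local} gives (S3) near the curve, and the solutions $A^{k,j}$ give it elsewhere. If (S4) failed, rescaling would give a silent sequence without events whose curvature does not tend to zero. This contradicts Lemma \ref{vanish}.
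\end{proof}

\section{Decay and smoothness of the limit}

Properties (S1)--(S4) pass to weak limits of translates along the curve. In this section, norms on a cube $\cB$ use covariant derivatives and are computed after rescaling $\cB$ to unit size.

\subsection{A weighted virial estimate}
Let $(\bar t,\bar x)$ be inertial coordinates in which the velocity $v$ is at rest, and let $\gamma$ be small. By (S2), the curve stays within bounded distance of a smooth curve $\bar y(\bar t)$ of speed at most $\gamma$. Put $z=\bar x-\bar y(\bar t)$ and $r=|z|$. These coordinates are used only to define multipliers.

Let $\Theta$ be smooth and constant on $(-\infty,0]$, with $0\le\Theta''\le\gamma$ and $\Theta(\tau)=\tau$ for large $\tau$. Set $\la\lambda\ra=\exp\Theta(\log|\lambda|)\sim1+|\lambda|$, and
\[
d=\la r\ra\,\big\la\gamma(\bar t-t_0)/\la r\ra\big\ra\sim1+r+|\bar t-t_0| .
\]
A \emph{weight} $m$ is a product of fixed powers of $\la r\ra$, $\la r/R\ra$ and $\la d/T\ra$, where $R,T\ge1$. Its exponent $a=r\pa_r\log m$ is bounded, and
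\[
r|\pa_{\bar t,r}a|+r|\pa_{\bar t}\log m|\les\gamma .
\]
We fix $a_0=n-2-\frac1{10}$.

\begin{lem}\label{virial}
Let $(D_t-\cD)U=g$, where $U\in L^\infty H^1\cap L^2L^p$ and $g\in L^1H^1$ locally. Put $|U|_1=|\uD U|+|U|/r$, and suppose that $\int m|U|_1^2<\infty$. If $\gamma$ is small in terms of the powers in $m$, then
\[
\int m|U|_1^2\les\int_{a<-1/2}m|U|_1^2+\int_{a>a_0}m\frac{|U|^2}{r^2}+\int mr\big(|g|_1+|F||U|\big)|U|_1 .
\]
The integrals are over space-time, and the constant is independent of $R,T,t_0$.
\end{lem}

\begin{proof}
Let $\pi=DU-g\,dt$. Its components in the original frame are $(\cD U,\uD U)$, and its covariant divergence and curl are $O(|\uD g|+|F||U|)$. In the barred frame let $T_{\alpha\beta}=\la\pi_\alpha,\pi_\beta\ra-\frac12g_{\alpha\beta}\la\pi_\delta,\pi^\delta\ra$. Consider the current
\[
m\Big(T_{\alpha j}z^j+k\la U,\pi_\alpha\ra+\frac{c\,z_\alpha}{2r^2}|U|^2\Big),\qquad k=\frac{n+a}2-\vartheta,\quad c=\Delta-\frac{a(n+a)}2 ,
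\]
where $z_0=0$ and $\Delta=(1+a)(n-2+a)$. Up to $O(\gamma m|U|_1^2)$ and the last integrand in the statement, its divergence is $m$ times
\[
\vartheta|\pi_0|^2+(1-\vartheta)\sum_j|\pi_j|^2+a|\pi_r|^2+(ak+c)\Big\la\pi_r,\frac Ur\Big\ra+\frac c2(n-2+a)\frac{|U|^2}{r^2}.
\]
For $\vartheta=0$ and $a>-1$, the part in $(\pi_r,U/r)$ is positive definite exactly when $\Delta<2c$, that is, when $a<n-2$. So for small $\vartheta>0$ the whole form is uniformly positive for $-\frac12\le a\le a_0$. For $a>a_0$ it is positive modulo $|U|^2/r^2$. Integrate against a cutoff at large $d$, and remove the cutoff.

The computation is justified by mollifying $U$ in the gauges of (S3). The commutators tend to zero in $L^1H^1$, because $\nabla A\in L^2L^{2n/3}$.
\end{proof}

For $k\ge s-1$, let $(H_k)$ be the statement that for every $\alpha<a_0/2$
\begin{equation}\tag{$H_k$}
\|F\|_{L^\infty H^{k+1}(\cB)}+\|F\|_{L^2W^{k,p}(\cB)}\les_\alpha r_\cB^{-\alpha}.
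\end{equation}

\begin{lem}\label{decay}
After passing to a weak limit of translates, $(H_{s-1})$ holds and we may take $y(t)=vt$.
\end{lem}

\begin{proof}
Let $N_\cB=\|F\|_{L^2H^s(2\cB)}$. By Proposition \ref{disp}(b), applied to a cutoff of $F$, the left side of $(H_{s-1})$ is $O(N_\cB)$. Let $e=\sum_{j\le s}\la r\ra^{2j-2s}|\uD^jF|^2$. By Hardy's inequality, $\int e\,dx\les1$ at each time. If $a\ge-\frac52$ and $\int me<\infty$, the weighted Hardy inequality gives
\[
\sum_\cB m_\cB r_\cB N_\cB^2\sim\int me\les\int m|\uD^sF|^2 .
\]
Here $m_\cB$ is the size of $m$ on $\cB$.

Apply Lemma \ref{virial} to $U=\uD^{s-1}F$. By \eqref{comm}, the last integrand contributes $O(m_\cB r_\cB N_\cB^3)$ on $\cB$. By (S1), $N_\cB\to0$ as $r_\cB\to\infty$, so the distant cubes can be absorbed. For weights with $-\frac52\le a\le a_0$ and $\int me<\infty$, we obtain
\begin{equation}\label{me}
\int me\les\int_{a<-1/2}me+\int_{r\le C}m .
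\end{equation}

First take $m=\la r\ra^{a_0}\la r/R\ra^{-a_0-1/2}\la d/T\ra^{-2}$, for which $\int me$ is finite. Here $a<-\frac12$ only where $r\sim d\gtrsim T$. So the right side of \eqref{me} is $O(R^{a_0+1/2}T^{1/2}+T)$, which is $O(T)$ for large $T$. By averaging there is a time $t_R$ with
\[
\int_{|t-t_R|\le R,\ r\le R}(1+|t-t_R|)^{-2}\la r\ra^{a_0}e\les1 .
\]
Translate $(t_R,y(t_R))$ to the origin and take a weak limit as $R\to\infty$.

For the new connection, the weights $m=\la r\ra^{a_0}\la d/R\ra^{-2}$ have $\int me<\infty$ for all $t_0$ and $R$, and they have $a\ge0$. So \eqref{me} gives $\int me\les R$. Taking $R\sim r_\cB$ and $t_0$ at $\cB$ gives $N_\cB\les r_\cB^{-a_0/2}$.

In particular $\int|x-y(t)|Q_{00}\,dx$ is bounded. The center of energy moves with velocity $v$ and stays within bounded distance of $y(t)$.
\end{proof}

\subsection{Compactness at high frequency}
Fix $p_1$ with $p<p_1<n/s$.

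\begin{lem}\label{compact}
Let $R,\eta>0$. If $r_\cB\le R$, then on $10\cB$ we have $F=F'+F''$, where $\|F'\|_{L^2W^{s-1,p_1}}\le C_{R,\eta}$ and $\|F''\|_{L^2W^{s-1,p}}\le\eta$.
\end{lem}

\begin{proof}
In the gauge of (S3), take $F''=P_{\ge\Lambda}F$. It suffices to consider a weakly convergent sequence $A^j$ of translates along the line, and to show that $F''\to0$ locally as $j\to\infty$ and then $\Lambda\to\infty$.

Note first that $\nu^{-2}\|P_\nu\pa A^j\|_{L^\infty(50\cB)}\to0$ as $\nu\to\infty$, uniformly in $j$. Otherwise rescaling would produce a nonzero dispersed solution, which is flat by (S4). A flat dispersed solution is zero.

Let $\cT_{\alpha\beta}$ be the weak limit of $\la D_\alpha w^j,D_\beta w^j\ra$, minus the same expression for the limit connection. This is a gauge invariant, positive semidefinite measure. The products \eqref{Pi} are bounded in $L^\infty L^2\cap L^2L^{2n/(n-1)}$ and converge almost everywhere along a subsequence, so they converge in $L^2_{loc}$. Normalize the projections so that $\sum P_\mu^2=1$, and put $u_\mu=P_\mu\nabla^{s-1}d\uA^j$. Then in each chart
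\[
\cT_{\alpha\beta}=\lim_{\Lambda\to\infty}\lim_{j\to\infty}\sum_{\mu\ge\Lambda}\la\pa_\alpha u_\mu,\pa_\beta u_\mu\ra .
\]

Let $D'$ be the covariant derivative of $P_{\le\mu/16}A^j$. Test the divergence identities for the stress tensor of $u_\mu$, and for $\la u_\mu,D'u_\mu\ra$, against a cutoff $\chi$. The errors are those estimated in \eqref{energyid} below. The small factor $\ep^\theta$ there comes only from $\nu^{-2}\|P_\nu\pa A\|_\infty$. The sums over $\nu$ converge geometrically away from $\mu$, and all kernels decay rapidly. So only large $\nu$ and points near $\operatorname{supp}\chi$ matter, and the errors vanish in the double limit. Thus $\cT$ is traceless and divergence free.

In the rest frame, $\int\cT_{00}$ is therefore constant, and $\frac d{d\bar t}\int\bar x^j\cT_{0j}=-\int\cT_{00}$. By $(H_{s-1})$, the first moment is bounded on average over unit time intervals. Hence $\cT=0$.

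Finally apply Lemma \ref{strich} below to $\chi u_\mu$, on boundedly many time intervals, absorbing the term with $A_0$. The source terms with a derivative on $\chi$ are small because $\cT=0$. The others are small by the localized forms of \eqref{p4} and \eqref{p6}. So $P_{\ge\Lambda}\pa\uA^j$ is locally small in $L^2W^{s-1,p}$. By the localized form of \eqref{p2}, so is $P_{\ge\Lambda}V$. Since $F$ is a linear combination of $\pa\uA$ and $V$, the lemma follows.
\end{proof}

\subsection{Higher derivatives}

\begin{lem}\label{smooth}
$(H_k)$ implies $(H_{k+1})$.
\end{lem}

\begin{proof}
The operator $\cD$ is skew-adjoint on $L^2$. For $0<h<1$ let $R_h=(1-h\cD)^{-1}$.

By $(H_k)$ and elliptic regularity, $\uA\in L^\infty H^{k+2}$ locally in the gauges of (S3). Consider the pairs $(j,\ell)$ with $j\le k+1$ and $\ell=2$, with $j\le k$ and $\ell=p$, or with $j\le s-1$ and $\ell=p_1$. For these, multiplication by $\uA$ maps $W^{j+1,\ell}$ to $W^{j,\ell}$ with small norm, up to lower order terms. For $k=s-1$ this holds because $(j+1)\ell<n$ and, by interpolation, $\|\nabla^i\uA\|_{n/(i+1)}$ is small for $i\le s$. For $k\ge s$ the potential is subcritical. So the flat interior estimates persist on a unit ball $B$:
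\begin{align}
\|f\|_{W^{j+1,\ell}(B)}&\les\|\cD f\|_{W^{j,\ell}(2B)}+\|f\|_{L^2(2B)},\label{ell1}\\
\|R_hf\|_{W^{j,\ell}(B)}+h\|R_hf\|_{W^{j+1,\ell}(B)}&\les_N\|f\|_{W^{j,\ell}(2B)}+h^N\|f\|_{L^2(\R^n)}.\label{ell2}
\end{align}
Rescaling $\cB$ replaces $h$ by $h/r_\cB$. So in what follows the last term of \eqref{ell2} is smaller than any power of $r_\cB^{-1}$.

Let $F_h=R_hF$ and $U=\cD^{k+1}F_h=h^{-1}(R_h-1)\cD^kF$. Put $\mathsf E=[D_t,\cD]=\alpha^j\operatorname{ad}E_j$. The resolvent identity in a temporal gauge gives $[D_t,R_h]=hR_h\mathsf ER_h$. Hence
\[
(D_t-\cD)U=g=R_hf,\qquad f=\mathsf E\cD^kF_h+\sum_{i=1}^k\cD^i(\mathsf E\cD^{k-i}F).
\]
Substitute $F=F_h-h\cD F_h$ into each factor of $f$. This gives $f=f_1+hf_2$, where $f_1$ contains only $F_h$, and
\[
|f_1|+|\uD f_1|+|f_2|+|F||U|\les\sum_{i+j\le k+1,\ i\le k}\big(|\uD^iF|+|\uD^iF_h|\big)|\uD^jF_h| .
\]
Define
\[
S_\cB=\|U\|_{L^\infty H^1\cap L^2L^p(\cB)},\qquad G_\cB=\|g\|_{L^1H^1(\cB)}+\||F||U|\|_{L^1L^2(\cB)}.
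\]
A star denotes a sum over boundedly many neighboring cubes. Fix $\alpha<\alpha'<a_0/2$, with $\alpha$ close to $a_0/2$. We claim that for every $\eta>0$, uniformly in $h$,
\begin{equation}\label{Gbound}
G_\cB\le\eta S_\cB^*+C_\eta r_\cB^{-\alpha'}.
\end{equation}

By \eqref{ell2} it suffices to bound the products above in $L^1L^2$. Also by \eqref{ell2}, $F_h$ obeys $(H_k)$ and Lemma \ref{compact}. By \eqref{ell1}, $\|F_h\|_{L^2W^{k+1,p}}\les S^*_\cB+r_\cB^{-\alpha'}$. The terms with $i\ge s$ occur only if $k\ge s$, and they have $j\le k$. They are bounded by $(H_k)$ and Sobolev embedding.

For $i\le s-1$, place the two factors in $L^2L^{2n/(3+2i)}$ and $L^2L^{2n/(n-3-2i)}$. On large cubes the first factor is small. On the other cubes split it by Lemma \ref{compact}. The part $F''$ is small. The part $F'$ lies in a better Lebesgue space, so the second factor can be interpolated between $W^{k+1,p}$ and $H^{k+1}$. This proves \eqref{Gbound}.

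Proposition \ref{disp}(b), applied to a cutoff of $U$, gives $S_\cB\les\|U\|_{L^2H^1(2\cB)}+G_\cB^*$. Now use Lemma \ref{virial} with
\[
m=\la r\ra^{2\alpha+2(k+2-s)}\la d/R\ra^{-4},
\]
which has $a\ge0$. After rescaling, the cube $\cB$ carries the weight $\omega_\cB=r_\cB^{1+2\alpha}\la d/R\ra^{-4}$. The sum $\sum\omega_\cB S_\cB^2$ is finite, since $S_\cB\les h^{-1}r_\cB^{1-\alpha'}$ by $(H_k)$. Also $\|U\|_{L^2L^2(\cB)}\les r_\cB^{-\alpha'}$. We obtain
\[
\sum\omega_\cB S_\cB^2\les\sum\omega_\cB\big(G_\cB S_\cB+G_\cB^2+r_\cB^{-2\alpha'}\big).
\]
By \eqref{Gbound}, the left side is $O(\sum\omega_\cB r_\cB^{-2\alpha'})=O(R)$. Taking $R\sim r_\cB$ and $t_0$ at $\cB$ gives $S_\cB\les r_\cB^{-\alpha}$. Apply \eqref{ell1} and let $h\to0$.
\end{proof}

By Sobolev embedding and \eqref{comm}, all covariant derivatives of $F$ are now bounded. So the connection is smooth in the gauge given by parallel transport along rays. In the rest frame, with $\alpha=\frac n2-\frac54$, it satisfies
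\begin{equation}\label{pointwise}
|D^jF(t,x)|\le C_j(1+|x|)^{-\frac n2-\frac34-j}\qquad\text{for all }t\in\R,\ j\ge0 .
\end{equation}

\section{Rigidity}\label{Srig}

The next result contradicts (S1), and so proves Theorem \ref{count}.

\begin{thm}[There are no lumps]
A smooth solution on $\R^{1+n}$, $n\ge6$, which satisfies \eqref{pointwise} is flat.
\end{thm}

\begin{proof}
\emph{Step 1. Gauge.} On $\{r=|x|>0\}$ choose a gauge with $A_r=0$. The connections induced on $\R\times\mathbb S^{n-1}$ converge as $r\to\infty$ to a flat one, which we gauge away. Then
\[
A_j(x)=-\int_1^\infty\lambda x^iF_{ij}(\lambda x)\,d\lambda,\qquad A_0(x)=-\int_1^\infty x^iF_{i0}(\lambda x)\,d\lambda .
\]
Thus $A_0$ is bounded, and $|\pa^jA|\les r^{-2-j}$ on $\{r\ge r_0\}$ for any $r_0>0$. Let $f=\pa_tF$ and $Y=|f|+r|\pa f|$. Differentiate $\Box_AF=F\cdot F$ and the two formulas above in $t$. For $r\ge r_0$ this gives
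\begin{equation}\label{ineq}
r^2|\Box f|\les_{r_0}\frac1r\Big(Y(x)+\int_1^\infty\lambda Y(\lambda x)\,d\lambda\Big).
\end{equation}

\emph{Step 2. A Carleman estimate in the mean.} Let $\mathsf M$ be a generalized limit of the averages over $[-T,T]$ as $T\to\infty$. Consider the smooth functions of $t$ which are bounded with all their derivatives, and complete them in the seminorm $(\mathsf M|u|^2)^{1/2}$. Translations act on this Hilbert space as a strongly continuous unitary group. So $\pa_t=i\tau$ with $\tau$ self-adjoint. Time derivatives, such as $f$, are orthogonal to $\ker\tau$.

For $\beta\ge2$ put
\[
\psi=\beta\Big(\log r+\frac{r_0}{2r}\Big),\qquad\|u\|_\beta^2=\int e^{2\psi}\,\mathsf M|u|^2\,r^{-2}dx .
\]
Let $u=\chi(r)f$, where $\chi=0$ for $r\le r_0$ and $\chi=1$ for $r\ge2r_0$. We claim that, uniformly in $\beta$,
\begin{equation}\label{carl}
\beta r_0\big\|r^{-1/2}(|u|+r|\pa u|)\big\|_\beta^2\les\|r^2\Box u\|_\beta^2
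\end{equation}
whenever the right side is finite.

By monotone convergence, we may project to one spherical harmonic of degree $\ell$ and to $\delta\le|\tau|\le\delta^{-1}$. Put $\Lambda=\ell+\frac{n-2}2$. Then $h=r^{(n-1)/2}u$ solves
\[
h_{rr}+\big(\tau^2-(\Lambda^2-\tfrac14)r^{-2}\big)h=r^{\frac{n-1}2}\Box u ,
\]
and $h,h_r\to0$ at infinity. Integrating from infinity and using Hardy's inequality, we find $r^\beta(|h|+|h_r|)\in L^2(dr)$. This justifies the following integrations by parts.

Let primes denote derivatives in $\log r$, and let $\zeta=e^\psi r^{(n-2)/2}u$. Then $e^\psi r^{(n+2)/2}\Box u=S\zeta+N\zeta$, where
\[
S\zeta=\zeta''+(\psi'^2-\Lambda^2+\tau^2r^2)\zeta,\qquad N\zeta=-2\psi'\zeta'-\psi''\zeta .
\]
In $L^2(dr/r)$ we compute
\[
2\operatorname{Re}(S\zeta,N\zeta)=\int4\psi''|\zeta'|^2+(4\psi'^2\psi''-\psi'''')|\zeta|^2+4\psi'r^2|\tau\zeta|^2 .
\]
For $r\ge r_0$ we have $\beta/2\le\psi'\le\beta$ and $\psi''=\psi''''=\beta r_0/2r$. So the right side controls $\int\psi''(|\zeta'|^2+\beta^2|\zeta|^2+r^2|\tau\zeta|^2)$. Pairing $S\zeta$ with $\psi''\zeta$ then bounds $\int\psi''\Lambda^2|\zeta|^2$ by $\|S\zeta+N\zeta\|^2$ as well. This proves \eqref{carl}.

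\emph{Step 3. Conclusion.} The integral operator in \eqref{ineq} is bounded for the norms $\|r^{-1}\cdot\|_\beta$ on $\{r\ge r_0\}$, uniformly in $\beta\ge2$. By \eqref{pointwise}, $\|r^{-1}\chi Y\|_{\beta}$ is finite for $\beta=2$. If it is finite for some $\beta$, then by \eqref{ineq} and \eqref{carl} it is finite for $\beta+\frac12$. So it is finite for every $\beta$.

For large $\beta$ we can absorb the right side of \eqref{carl}, except for the part with $r\le2r_0$. This gives $\|r^{-1/2}\chi Y\|_\beta\les e^{\psi(2r_0)}$. Let $\beta\to\infty$ and then $r_0\to0$. We find that $\mathsf M|f|^2=0$, and hence $\mathsf M|\pa_tA|^2=0$, for all $x\ne0$.

Now $E=\pa_t\uA-\uD A_0$, and $\int\la E,\uD A_0\ra\,dx=0$ by the Gauss law. So $\mathsf M\int|E|^2dx=0$. The moment $\int x^jQ_{0j}\,dx$ is bounded, so $\mathsf M\int\sum_jQ_{jj}\,dx=0$. By \eqref{trace}, $\mathsf M\int|\uF|^2dx=0$ too. The conserved energy is therefore zero.
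\end{proof}

\section{Proof of the estimates for dispersed solutions}\label{Sdisp}

We now derive Proposition \ref{disp} from Proposition \ref{param}. Define $q_1$ by $n/q_1=n/2-2/3$.

\begin{lem}\label{strich}
Let $u$ have frequency $\sim\mu$. Let $B_\nu=0$ for $\nu>\mu/16$, and let $Z(B)$ be small in terms of $M$. If $(\Box+2B\cdot\nabla)u=g^1+g^2$, then
\[
\|\pa u\|_{L^\infty L^2}+\mu^{-3/4}\|\pa u\|_{L^2L^q}\les\|\pa u(t_0)\|_2+\mu^{5/12}\|g^1\|_{L^{4/3}L^{q_1'}}+\|g^2\|_{L^1L^2}.
\]
\end{lem}

\begin{proof}
Let $\mathcal L=\Box+2\sum_\lambda\sum_{\nu\le\kappa_0\lambda}B_\nu\cdot\nabla P_\lambda$. Given data at any time, apply the rescaled Proposition \ref{param}(iii) to each dyadic piece, with $\nu_0$ very small. Project the result to frequency $\sim\lambda$, and sum. The sum obeys the energy and $L^2L^q$ bounds, and it attains the data up to a relative error $o_{\kappa_0}(1)$.

Its image under $\mathcal L$ is $O_{\kappa_0}(Z(B)^{1/2})$ in $\ell^2L^1L^2$. Indeed, apart from (ii), the errors are commutators and differences of frequency cutoffs. They have the form $\nabla B_\nu\cdot u_\lambda$ with $\nu\les\lambda$. We estimate them in $L^2L^{4n/5}\times L^2L^q$, which gains $(\nu/\lambda)^{1/4}$.

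Write the equation as a first order system. Duhamel's formula and a Neumann series remove both errors. Solutions are unique since $B$ is bounded, so the propagator of $\mathcal L$ obeys the homogeneous estimate. The same argument works in the neighboring Sobolev spaces. It also works for $\mathcal L^*$, which differs from $\mathcal L$ by terms of the above form.

The left side of the estimate controls $\mu^{-5/12}\|\pa u\|_{L^4L^{q_1}}$. So duality and the Christ--Kiselev lemma \cite{CK} give the inhomogeneous estimate. Finally, $\mathcal Lu$ and $(\Box+2B\cdot\nabla)u$ also differ by terms of the above form.
\end{proof}

\subsection{Product estimates}
Let $\mathcal P$ be the Leray projection. In the Coulomb gauge,
\[
\Box\uA=\mathcal P\big(-2[A^\alpha,\pa_\alpha\uA]+[A^j,\nabla A_j]+A\cdot V\big).
\]
Both $\Box\uA$ and $\nabla\pa A_0$ are singular integrals of $\cN=A\cdot\pa A+A\cdot V$.

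Call a dyadic product $A\cdot\pa A$ \emph{balanced} if the two frequencies are comparable, or if the derivative falls on the lower one. Then $g_\mu=g^1_\mu+g^2_\mu$, where $g^2_\mu=P_\mu\mathcal P(A\cdot V)$ and $g^1_\mu$ is a superposition of balanced products of translates. For the first term of the equation this is the usual commutator identity. For the second it holds because $\mathcal P\nabla=0$.

Let $d_\mu=\mu^{s-5/12}\|P_\mu\pa A\|_{q_1}$ and $\theta=1/(12n)$. We have $\|P_\mu\pa A\|_\infty\les\mu^2\min(\ep,a_\mu)$. By interpolation,
\[
d_\mu\les\ep^\theta b_\mu^{1/2},\qquad d_\mu\les(a_\mu b_\mu)^{1/2}.
\]
We claim that at each time
\begin{align}
\mu^{s-1}\|P_\mu\cN\|_2+\mu^s\|P_\mu V\|_2&\les\ep\,\td a_\mu,\label{p1}\\
\mu^{s-1/2}\|P_\mu\cN\|_2+\mu^{s+1/2}\|P_\mu V\|_2&\les\ep^\theta\,\td b_\mu,\label{p2}\\
\mu^{n/q-2}\|P_\mu\cN\|_q&\les\td{(b^2)}_\mu,\label{p3}\\
\mu^s\|g^2_\mu\|_2&\les\ep^\theta\|b\|\,\td b_\mu,\label{p4}\\
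\mu^s\|g^1_\mu\|_2&\les_\kappa\|b\|\,\td b_\mu,\label{p5}\\
\mu^{s+5/12}\|g^1_\mu\|_{q_1'}&\les_\kappa\ep^\theta\|b\|^{1/2}\,\td b_\mu.\label{p6}
\end{align}
Each follows from the H\"older and Bernstein inequalities. The table lists the spaces for the two factors and the resulting power of the frequency ratio.
\[
\begin{array}{c|cc|cc}
&\text{low}\times\text{high}&\text{gain}&\text{high}\times\text{high}&\text{gain}\\ \hline
\eqref{p1}&L^\infty\times L^2&1&L^{n/2}\times L^2&s+1\\
\eqref{p2}&L^{3n/2}\times L^{q_1}&1/12&L^{q_1}\times L^{q_1}&2s+1/6\\
\eqref{p3}&L^\infty\times L^q&1/2&L^q\times L^q&2s-1/2\\
\eqref{p4}&L^\infty\times L^2&1/2&L^q\times L^2&2s+3/4\\
\eqref{p5}&L^{4n/5}\times L^q&1/4&L^q\times L^q&2s-1/2\\
\eqref{p6}&L^{3n/4}\times L^{q_1}&1/6&L^q\times L^{q_1}&2s-1/6
\end{array}
\]
In \eqref{p2} both factors are bounded by $d$. In \eqref{p6} one is bounded by $b$ and the other by $d$. One first proves \eqref{p1} and \eqref{p2} for $A\cdot A$. This term then obeys the same bounds as $\pa A$, which disposes of the cubic terms. In \eqref{p4} the factor $V$ is estimated by \eqref{p2}, and if it has the lower frequency one uses the spaces of \eqref{p5}. This proves part (d).

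\subsection{Proof of (a)}
We first show that $X=\int\|b\|^2dt\les1$. We may assume that the solution is regular and that $I$ is compact. By continuity in $I$, it suffices to prove a bound $X\le C(M)$ under the hypothesis $C_\kappa\ep^\theta(1+X)^2\le1$. Here $\kappa=\kappa(M)$ is chosen below.

Let $D'$ be the covariant derivative of $A'=P_{\le\kappa\mu}A$, and let $u=P_\mu\uA$. Put $e_\mu=\mu^{2s}\|D'u\|_2^2\sim\mu^{2s}\|\pa u\|_2^2$. In the energy identity for $\Box_{A'}$, $D'u$ is paired with $g_\mu$ and with $(\pa A'+A'\cdot A')\cdot u$. The latter also obeys \eqref{p6}. Hence
\begin{equation}\label{energyid}
\sum_\mu|\dot e_\mu|\les_\kappa\ep^\theta\sum_\mu\big(\|b\|^{1/2}\td b_\mu d_\mu+\|b\|\td b_\mu a_\mu\big)\les\ep^\theta\|b\|^2 .
\end{equation}
Therefore $\sum_\mu\sup_te_\mu\les1$, with a constant independent of $\kappa$.

Let $X_\mu=\int b_\mu^2dt$ and $B=\operatorname{ad}\uA'$. By \eqref{d2}, we can cut $I$ into
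\[
O\Big(1+\sum_\nu\min(1,\kappa\mu/\nu)X_\nu\Big)
\]
intervals on which $Z(B)$ and $\|A_0'\|_{L^1L^\infty}$ are small. Apply Lemma \ref{strich} on each of them, bounding the data by $\sup_te_\mu$ and the sources by \eqref{p4} and \eqref{p6}. Use \eqref{p2} for the contribution of $A_0$ to $b_\mu$. The result is
\[
X_\mu\le\alpha_\mu\Big(1+\sum_\nu\min(1,\kappa\mu/\nu)X_\nu\Big)+\beta_\mu,\qquad\sum\alpha_\mu\le C_1,\quad\sum\beta_\mu\le1 ,
\]
where $C_1\ge1$ is independent of $\kappa$.

Let $\omega_\mu=\prod_{\nu\le\mu}(1+4\alpha_\nu)^{-1}\ge e^{-4C_1}$. By telescoping, $\sum_{\mu>\nu}\alpha_\mu\omega_\mu\le\omega_\nu/4$. If $\kappa\le e^{-4C_1}/4C_1$, then also $\kappa\sum_{\mu\le\nu}\alpha_\mu\omega_\mu\le\omega_\nu/4$. Thus $\sum\omega_\mu X_\mu\le2(C_1+1)$, which is the required bound.

Now cut $I$ into $O(1)$ intervals on which $\int\|b\|^2dt$ is small. On each of them, (a) follows in every norm from Lemma \ref{strich} and \eqref{d2}, with \eqref{p1} and \eqref{p2} for $A_0$. This step applies to weak limits as well.

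\subsection{Proof of (b) and (c)}
Let $A$ be regular. The expression $(\Box+2\operatorname{ad}P_{\le\mu/16}A^\alpha\pa_\alpha)P_\mu u-P_\mu\Box_Au$ has two parts. The first is $P_\mu((\pa A+A\cdot A)\cdot u)$, which we estimate in $L^2L^{2n/3}\times L^2L^p$. The second consists of balanced products of $A$ and $u$, which we estimate as in \eqref{p5}. The high$\times$high gain is now $s-\frac12>0$. Lemma \ref{strich} on $O(1)$ intervals gives
\begin{equation}\label{wave}
\|Du\|_{L^\infty L^2}+\|u\|_{L^2L^p}\les\|Du(t_0)\|_2+\|\Box_Au\|_{L^1L^2}.
\end{equation}

By (a), $D^iF\in L^2L^{2n/(3+2i)}$ for $i\le s-1$. By Sobolev embedding, for such $i$,
\begin{equation}\label{tame}
\|D^iF\cdot D^{k-i}u\|_2\les\|D^iF\|_{2n/(3+2i)}\|\uD^iD^{k-i}u\|_p .
\end{equation}
A solution of $D_tu=\cD u$ satisfies $\Box_Au=F\cdot u$. So (b) for $j=1$ follows from \eqref{wave}, Gronwall's inequality and Duhamel's formula. The cases $j\le s$ follow by commuting with $\uD^{j-1}$ and using \eqref{tame}. For a weak limit $A$, approximation produces a solution which obeys (b). It is the only solution in $L^\infty H^1$, by conservation of the $L^2$ norm.

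For (c), apply \eqref{wave} to $D^kF$, by induction on $k\ge s$. The terms of \eqref{comm} with $\min(i,j)\le s-1$ are handled by \eqref{tame} and Gronwall's inequality. The others occur only for $k\ge2s\ge s+1$, and they are bounded by the previous steps and Sobolev embedding. The norms with $k<s$ are controlled by the energy and interpolation. \qed

\section{Completion of the proof: construction of the half-wave operators}\label{Spar}

It remains to prove Proposition \ref{param}. Let $\Delta_\perp=\Delta-(\omega\cdot\nabla)^2$. The following lemma, used with \eqref{decomp}, takes the place of the angular cutoffs and square sum norms of \cite{RT,KS}.

\begin{lem}\label{angular}
Let $h$ be a divergence free one-form of frequency $\sim1$. If $2\le p_1\le p_2\le\infty$ and $0\le\sigma<n-2-n(\frac12-\frac1{p_1}+\frac1{p_2})$, then
\[
\|\Delta_\perp^{-1}(\omega\cdot h)\|_{L^{p_2}_xH^\sigma_\omega}\les\|h\|_{p_1}.
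\]
\end{lem}

\begin{proof}
Since $\xi\cdot\hat h=0$, we may replace $\omega$ in the numerator by its component orthogonal to $\xi$. Let $k_\theta(\omega,\xi)$ be the dyadic piece of the symbol on which $\sin\angle(\omega,\xi)\sim\theta$. It has size $\theta^{-1}$, and each derivative costs $\theta^{-1}$. Its support has measure $O(\theta^{n-1})$ in either variable. By Schur's test it defines a map $L^2_\xi\to H^\sigma_\omega$ of norm $O(\theta^{n-2-\sigma})$. So does $(1-\theta^2\Delta_\xi)^nk_\theta$. Hence at the point $x$ this piece has $H^\sigma_\omega$ norm at most
\[
C\theta^{n-2-\sigma}\big\|(1+\theta^2|y|^2)^{-n}h(x+y)\big\|_{L^2_y}.
\]
Apply Young's inequality and sum over $\theta$.
\end{proof}

We use three cases:
\begin{itemize}
\item $(p_1,p_2)=(2,\infty)$ and $\sigma_1=\frac n2+\frac34$;
\item $(p_1,p_2)=(q,\infty)$ and $\sigma_2=\frac n2-\frac38$;
\item $(p_1,p_2)=(2,n+\frac18)$ and $\sigma_3$ slightly larger than $\frac n2$.
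\end{itemize}
All three are allowed because $n\ge6$. All three $\sigma_i$ exceed $\frac{n-1}2$, so the spaces $H^{\sigma_i}_\omega$ are algebras.

\subsection{The symbol}
We first smooth $B$ in time. Extend $B_\nu$ outside $I$ as a free wave. Let $B_\nu'$ be its smooth truncation to time frequencies $|\tau|\les\nu$, with a cutoff equal to one for $|\tau|\le8\nu$. After rescaling $\nu$ to $1$, we have $B_\nu-B'_\nu=\mathsf k*\Box B_\nu$. Here $\mathsf k$, $\pa_t\mathsf k$ and, away from $t=0$, $\pa_t^2\mathsf k$ lie in $(L^1\cap L^\infty)_tL^1_x$. So $\|B-B'\|_{L^1L^\infty}\les Z(B)$, which is acceptable in (ii). Also both $B'_\nu$ and $\nu^{-1}\pa_tB_\nu'$ satisfy the hypotheses on $B_\nu$, up to constants and without jumps. We replace $B$ by $B'$.

Let $L=\pa_t+\omega\cdot\nabla$ and
\[
\Psi_\nu=-(\pa_t-\omega\cdot\nabla)\Delta_\perp^{-1}(\omega\cdot B_\nu).
\]
This is a real skew matrix, and $L\Psi_\nu+\omega\cdot B_\nu=\Delta_\perp^{-1}(\omega\cdot\Box B_\nu)$. By Lemma \ref{angular},
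\begin{align}
\|(\Psi_\nu,\nu^{-1}\pa\Psi_\nu)\|_{L^\infty_xH^{\sigma_1}}&\les1,\label{s1}\\
\|(\Psi_\nu,\nu^{-1}\pa\Psi_\nu)\|_{L^\infty_xH^{\sigma_2}}&\le\nu^{-1/2}\beta_\nu(t),\label{s2}\\
\|(L\Psi_\nu+\omega\cdot B_\nu,\ \nu^{-1}\Box\Psi_\nu)\|_{L^\infty_xH^{\sigma_2}}&\le z_\nu(t),\label{s3}
\end{align}
where $\int_I\sum(\beta_\nu^2+z_\nu)\,dt\les Z(B)$.

Put $\Psi^h=\Psi_{2^{\lceil h\rceil}}$ for real $h$. Define $O(h,h')$ for $h\ge h'$ by
\[
\pa_hO(h,h')=\Psi^hO(h,h'),\qquad O(h',h')=1 .
\]
Set $O=O(0,h_0)$, where $h_0=\lfloor\log_2\nu_0\rfloor$. For orthogonal matrices, the tame product estimate gives $\|gg'\|_{H^\sigma}\les\|g\|_{H^\sigma}+\|g'\|_{H^\sigma}$. Repeated bisection of $[h',h]$ and \eqref{s1} therefore give
\begin{equation}\label{log}
\|O(h,h')\|_{L^\infty H^{\sigma_1}}\les(1+h-h')^C .
\end{equation}
Let $\operatorname{Ad}_h$ denote conjugation by $O(0,h)$. With integrals over $[h_0,0]$,
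\begin{align*}
\pa O\,O^{-1}&=\int\operatorname{Ad}_h\pa\Psi^h\,dh,\\
\Box O\,O^{-1}&=\int\operatorname{Ad}_h\Box\Psi^h\,dh+2\iint_{h>h'}\operatorname{Ad}_h\pa^\alpha\Psi^h\,\operatorname{Ad}_{h'}\pa_\alpha\Psi^{h'}\,dh\,dh' .
\end{align*}
In particular $\|\pa O\,O^{-1}\|_{L^\infty H^{\sigma_1}}\les\kappa_0$.

\subsection{Proof of (i) and (iii)}
Let $\chi$ be a smooth symbol supported in an annulus. The operator $\Phi(t)\chi\Phi(t')^*$ has amplitude $O(t,x,\omega)O(t',x',\omega)^*\chi(\xi)$. Suppose the two space-time points are at distance $\sim R\ge2$. The factors with $\nu\le R^{-2n}$ then cancel, up to an error $O(R^{1-2n})$. So we may replace $O$ by the product $O_R$ of the remaining factors. By \eqref{log}, $\|O_R\|_{L^\infty H^{\sigma_1}}\les(\log R)^C$.

Let $t=t'$, and cut off the kernel with a smooth function $\rho_R(x-x')$ supported where $|x-x'|\sim R$. Expand $O_R$ in an orthonormal basis $e=(e_j)$ of $H^{\sigma_1}$. The operator becomes the Fourier multiplier $\hat\rho_R*(\chi\,e\otimes\bar e)$, composed on both sides with multiplication operators of norm $O((\log R)^C)$. Since $\sigma_1>\frac{n+1}2$, the map $\xi\mapsto\chi\,e\otimes\bar e$ is Lipschitz with values in the operators on $\ell^2$. Also $\int\hat\rho_R=0$. So this piece has norm $O(R^{-1}(\log R)^C)$ on $L^2$.

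For $|x-x'|\les R_0$, the amplitude is $(1+O(\kappa_0R_0))\chi$. Thus
\[
\|(2\pi)^{-n}\Phi(t)\chi\Phi(t)^*-\chi(-i\nabla)\|_{L^2\to L^2}\les R_0^{-1/2}+\kappa_0R_0^{n+1}.
\]
This gives the $L^2$ bound. By \eqref{decomp}, $\pa_t\Phi f=\Phi(-i|\xi|f)+O(\kappa_0\|f\|_2)$ in $L^2$, and (iii) follows. The same argument applies to $\chi=|\xi|^2(1+|\xi|^2)^{-n-1}$. So for $f$ with arbitrary support,
\begin{equation}\label{allfreq}
\|\Phi(t)f\|_2\les\||\xi|^{-1}(1+|\xi|)^{n+1}f\|_2 .
\end{equation}

Next, let $g$ be supported in an annulus and let $\sigma>n/2$. Then
\begin{equation}\label{dispersive}
\Big|\int e^{i(x\cdot\xi-t|\xi|)}g(\xi)\,d\xi\Big|\les(1+|t|+|x|)^{-\frac{n-1}2}\|g\|_{H^\sigma}.
\end{equation}
To see this, convolve $\check g$ with the free kernel and use the Cauchy--Schwarz inequality. Hence the kernel of $\Phi(t)\chi\Phi(t')^*$ is $O(R^{-(n-1)/2}(\log R)^C)$. Since $(n-1)(\frac12-\frac1q)>1$, its norm from $L^{q'}$ to $L^q$ is integrable in $t-t'$. This proves the $L^2L^q$ bound. The bounds for $\pa\Phi f$ follow from \eqref{decomp}.

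\subsection{Proof of (ii)}
The operator $(\Box+2B\cdot\nabla)\Phi$ has amplitude $(2i|\xi|c_1+c_0)O$, where
\[
c_1=LO\,O^{-1}+\omega\cdot B,\qquad c_0=(\Box O+2B\cdot\nabla O)O^{-1}.
\]
By \eqref{decomp} it suffices to bound $c_0$ and $c_1$ in $L^1_tL^\infty_xH^{\sigma_2}$. Each term of $c_0$ carries a positive power of $\nu$, which absorbs the logarithms in \eqref{log}. Next,
\[
c_1=\int(\operatorname{Ad}_h-1)L\Psi^h\,dh+\sum_{\nu>2^{h_0}}(L\Psi_\nu+\omega\cdot B_\nu)+\sum_{\nu\le2^{h_0}}\omega\cdot B_\nu .
\]
By \eqref{s3}, the two sums contribute $O(Z(B)+\nu_0|I|)$. In the integral we write
\[
\operatorname{Ad}_h-1=\int_h^0\operatorname{ad}\Psi^{h'}\,\operatorname{Ad}O(h',h)\,dh' .
\]
By \eqref{s2} and \eqref{log}, the integral is bounded at each time by
\[
\sum_{\nu\le\nu'}(\nu/\nu')^{1/2}\big(\log(2\nu'/\nu)\big)^C\beta_\nu\beta_{\nu'}\les\sum_\nu\beta_\nu^2 .
\]

\subsection{Proof of (iv)}
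In polar coordinates,
\[
\Phi f=\int_{\mathbb S^{n-1}}O(t,x,\omega)\,(\pa_\tau^nH)(x\cdot\omega-t,\omega)\,d\omega ,
\]
where $H(\tau,\omega)$ is a constant times the inverse Fourier transform of $\rho^{-1}f(\rho\omega)$ in $\rho$. Apply \eqref{allfreq} to positive and negative $\rho$. For arbitrary $H$, it bounds the integral in $L^2_x$ by $\|H\|_{L^2_\omega H^{2n}_\tau}$.

Let $\zeta$ be the convolution of the Heaviside function with a Schwartz function of integral one whose Fourier support lies in $[-\frac1{16},\frac1{16}]$. Let $f_+$ and $f_-$ correspond to $\zeta H$ and $(1-\zeta)H$. For $|x|\le t-K$ only the values at $\tau\le-K$ enter, and there $\zeta$ decays rapidly. This proves the bound for $f_+$, and $f_-$ is symmetric. The time derivative is handled by \eqref{decomp}.

\subsection{Proof of (v)}
By \eqref{log}, both $\|O\|_{L^\infty H^{\sigma_1}}$ and $\|f\|_{H^{\sigma_1}}$ are $O((\log T)^C)$. So \eqref{dispersive} gives the pointwise bound.

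Expand $O=\sum o_je_j$ in $H^{\sigma_1}$. Then $\psi=\sum o_j\psi_j$, where $\psi_j$ is the free half wave with Fourier data $e_jf$. Since $\sum|\nabla_\omega e_j|^2\les1$, we have $\sum\|e_jf\|_{H^1}^2\les\|f\|^2_{H^1}$. The conformal energy of the $\psi_j$ and of $|\nabla|^{-1}\psi_j$ now bounds $(|x|-T)\psi$. It also bounds, by $T^{-1}(\log T)^C$, the terms in which $\pa_t+\pa_r$ or an angular derivative falls on $\psi_j$.

If the derivative falls on $O$, we use \eqref{decomp} with $\sigma_3$. Let $p_2=n+\frac18$. Lemma \ref{angular} gives $\|\pa\Psi_\nu\|_{L^{p_2}H^{\sigma_3}}\les\nu^{1-n/p_2}$, so $\|\pa O\|_{L^{p_2}H^{\sigma_3}}\les(\log T)^C$. The square function is bounded in $L^2$. By \eqref{dispersive} and duality in $H^{\sigma_3}$, it is $O(T^{-(n-1)/2}(\log T)^C)$ in $L^\infty$. These terms are therefore $O(T^{-(n-1)/p_2}(\log T)^C)$ in $L^2$, and $(n-1)/p_2>4/5$.

This proves Proposition \ref{param}, and with it Proposition \ref{disp}, Theorem \ref{count} and Theorem \ref{main}. \qed

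\end{document}
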